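\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\HH}{\mathbb H^2}
\newcommand{\RR}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Global Smooth Isometric Immersions of Unbounded Domains\\ of the Hyperbolic Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study which domains of the hyperbolic plane can be realized as smooth surfaces in $\RR^3$. The problem is governed by the sine-Gordon equation, and the surface becomes singular where its two asymptotic directions coincide. It is proved that there is an absolute constant $R$ such that a simply connected domain has a $C^\infty$ isometric immersion whenever its $R$-neighborhood contains no ideal triangle. Nothing is assumed about the convexity, the boundary, the width or the number of ends of the domain. The condition is then shown to be necessary up to a bounded distance: a domain containing the $R$-neighborhood of an ideal triangle has no $C^2$ isometric immersion. Hence the universal covers of all uniform neighborhoods of a connected set can be immersed if and only if none of these neighborhoods contains an ideal triangle. As an application, the hyperbolic plane is the union of two simply connected domains which can be immersed.
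\\[6pt]
{\sl 2020 Mathematics Subject Classification:} 53A05, 53C42, 35L71.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the global existence of smooth isometric immersions into $\RR^3$ of domains of the hyperbolic plane $\HH$, whose curvature is $-1$. By Hilbert's theorem \cite{Hi} the whole plane has no such immersion. On the other hand, the classical surfaces of revolution realize every horodisk and every strip of constant width about a geodesic, and so every bounded domain. Which unbounded domains can be realized? Does the answer depend on their area, on their width, or on the number of their ends? Is there one configuration which accounts for all obstructions?

These questions have been studied for domains of special shapes; see \cite{Ro,HH} for accounts. Efimov \cite{Ef} proved that a half-plane cannot be immersed, and Vorob'eva \cite{Vo} extended this to the class $C^2$. In the positive direction, Poznyak \cite{P1} immersed strips of variable negative curvature by a small parameter method. In \cite{P2} he immersed two classes of ideal polygons, including those with finitely many sides. Kaidasov and Shikin \cite{KS} immersed a convex domain containing two horodisks. Tunitsky \cite{Tu} immersed strips of arbitrarily varying width about a geodesic, also for variable curvature. To our knowledge, no criterion applying to domains of arbitrary shape has been given.

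Write $N_r(E)=\{p\in\HH:\dist(p,E)<r\}$. An ideal triangle is the closed convex hull in $\HH$ of three distinct points at infinity. Immersing a simply connected domain $\Omega$ amounts to covering it by a Chebyshev net, in which the metric reads
$$
du^2+2\cos\omega\,du\,dv+dv^2,\qquad \omega_{uv}=\sin\omega,\qquad 0<\omega<\pi .
$$
The equation itself has global solutions. The difficulty is to keep $\omega$ strictly between $0$ and $\pi$ until the net has covered the prescribed domain.

Our main result is that this can be done whenever $N_R(\Omega)$ contains no ideal triangle, where $R$ is an absolute constant. The domain may be arbitrarily wide, may wind around the whole plane, and may branch infinitely often. To show that the hypothesis is the right one, we also prove that the $R$-neighborhood of an ideal triangle has no $C^2$ isometric immersion. Thus the simply connected domains which can be immersed are determined up to moving the boundary by a bounded distance. Domains lying between the two conditions are not decided, and we do not look for the best constants. An ideal triangle itself can be immersed \cite{P2}, so it is an obstruction only after it has been thickened.

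For the existence, we tile $\HH$ by ideal triangles whose centers lie far from $\Omega$, and whose cusps leave $\Omega$ infinitely often. The domain is thereby cut into bounded pieces of cusps. Each piece is wrapped around a thin part of a pseudosphere, and adjacent pieces are joined by solving a Cauchy problem with small data. The decomposition of an ideal triangle into three cusps and a central part is the one used by Thurston \cite{Th}. The vertices are found by a nested interval argument familiar from badly approximable numbers \cite{Sc}. The use of nets which nearly collapse to a family of geodesics goes back to \cite{P1}. The new ingredient is the tiling, and it is there that the absence of ideal triangles is used. For the necessity, we start from the formula of Hazzidakis \cite{Ha} and show that far from the boundary every net is nearly collapsed in this way.

In $\S\,2$ the problem is formulated and the results are stated. The tiling is constructed in $\S\,3$, and the net in $\S\,4$. The necessary condition is derived in $\S\,5$. The proofs of the main theorems are completed in $\S\,6$.

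\section{Formulation of the isometric immersion problem}

\subsection{Governing equations}

\begin{definition}
A smooth net on an open set of $\HH$ is an unordered pair of line fields which, near each point, are spanned by the vectors $\partial_u,\partial_v$ of a smooth coordinate system with $|\partial_u|=|\partial_v|=1$.
\end{definition}

Let $\omega\in(0,\pi)$ be the angle between $\partial_u$ and $\partial_v$. The form $2\sin\omega\,du\,dv$ satisfies the Gauss and Codazzi equations. On a simply connected surface the fields $\partial_u,\partial_v$ can be chosen globally, and Bonnet's theorem gives the following classical fact.

\begin{lemma}\label{bonnet}
If a domain of $\HH$ carries a smooth net, then its universal cover has a $C^\infty$ isometric immersion into $\RR^3$.
\end{lemma}

The converse holds with very little regularity.

\begin{lemma}[\cite{HW}; see also \cite{DS}]\label{hw}
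A $C^2$ surface of curvature $-1$ in $\RR^3$ has local $C^1$ parametrizations $\mathbf r(u,v)$ by asymptotic lines such that $|\mathbf r_u|=|\mathbf r_v|=1$, and $\mathbf r_{uv}$, $\mathbf r_{vu}$ exist, are continuous and are equal.
\end{lemma}

Here $\mathbf r_{uv}$ is orthogonal to $\mathbf r_u$ and $\mathbf r_v$. So each of $\partial_u,\partial_v$ is parallel along the integral curves of the other.

For the construction it is convenient to use the diagonals of the net. If $0<\theta<\pi/2$, the metric
\begin{equation}\label{metric}
\sin^2\theta\,dx^2+\cos^2\theta\,dy^2
\end{equation}
has curvature $-1$ if and only if
\begin{equation}\label{sg}
\theta_{yy}-\theta_{xx}=\sin\theta\cos\theta .
\end{equation}
The commuting unit fields $\partial_y\pm\partial_x$ then form a net.

\subsection{Pseudospherical nets}

Let $K\ne0$ be a parabolic Killing field. In a suitable upper half-plane model $\{z_2>0\}$ one has $K=\partial_{z_1}$ and $|K|=1/z_2$. On the horodisk $\{|K|<1\}$ put
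$$
x=z_1,\qquad \sin\theta=|K|,\qquad dy=\pm\frac{dz_2}{z_2\cos\theta}.
$$
The metric becomes \eqref{metric}, with $\theta$ independent of $x$. The resulting net is denoted by ${\mathscr N}(K)$. It is the asymptotic net of the pseudosphere, and ${\mathscr N}(-K)={\mathscr N}(K)$. Its $x$-lines are the horocycles centered at the fixed point of $K$, and its $y$-lines are geodesics ending there. Every compact set lies in the domain of ${\mathscr N}(\varepsilon K)$ for small $\varepsilon>0$.

\subsection{Main results}

\begin{theorem}\label{main}
There is an absolute constant $R>0$ such that the following holds for every domain $\Omega\subset\HH$.

{\rm(i)} If $N_R(\Omega)$ contains no ideal triangle, then the universal cover of $\Omega$ has a $C^\infty$ isometric immersion into $\RR^3$. In particular, so does $\Omega$ if it is simply connected.

{\rm(ii)} If $\Omega$ contains $N_R(\Delta)$ for an ideal triangle $\Delta$, then neither $\Omega$ nor its universal cover has a $C^2$ isometric immersion into $\RR^3$.
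\end{theorem}

This gives a necessary and sufficient condition in which no constant appears.

\begin{theorem}\label{iff}
For a nonempty connected set $E\subset\HH$ the following are equivalent.

{\rm(i)} For every $r>0$, the universal cover of $N_r(E)$ has a $C^\infty$ isometric immersion into $\RR^3$.

{\rm(ii)} For every $r>0$, it has a $C^2$ isometric immersion into $\RR^3$.

{\rm(iii)} None of the sets $N_r(E)$ contains an ideal triangle.
\end{theorem}

The next statement shows how large the domains in Theorem \ref{main} (i) can be.

\begin{theorem}\label{examples}
{\rm(i)} $\HH$ is the union of two simply connected domains, each of which has a $C^\infty$ isometric immersion into $\RR^3$.

{\rm(ii)} Some simply connected domain containing infinitely many disjoint horodisks has a $C^\infty$ isometric immersion into $\RR^3$.
\end{theorem}

\section{Ideal triangulations adapted to a domain}

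In this section and the next, $\Omega$ is a domain such that $N_R(\Omega)$ contains no ideal triangle. A point $p$ is called \emph{free} if $\dist(p,\Omega)\ge\rho$. The absolute constants $\rho<R$ are fixed in the proof of Proposition \ref{tiling}.

\subsection{Rays which stay near the domain}

Since $N_R(\Omega)\ne\HH$, there is a free point $o$. Identify the circle at infinity with the unit circle at $o$. Write $|\xi-\eta|$ for the angular distance and $|A|$ for the length of an arc. For $0<t\le1$, let $[\xi,t]$ be the point at distance $\log(1/t)$ from $o$ in the direction $\xi$, and put $[\xi,t]=o$ for $t>1$. We use three elementary facts of hyperbolic geometry.

\begin{itemize}
\item[(H1)] If $t/\lambda\le t'\le\lambda t$ and $|\xi-\eta|\le\lambda t$, then $\dist([\xi,t],[\eta,t'])\le C(\lambda)$.
\item[(H2)] The geodesic with endpoints $\xi,\eta$ is within an absolute Hausdorff distance of the set $\{[\xi,t],[\eta,t]:0<t\le|\xi-\eta|\}$.
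\item[(H3)] A point within distance $r$ of all three sides of an ideal triangle is within distance $C(r)$ of its center.
\end{itemize}

Set
$$
h(\xi)=\inf\{t\in(0,1]:[\xi,t]\mbox{ is free}\}\in[0,1].
$$
If $h(\xi)>0$, then $[\xi,h(\xi)]$ is free, and the rest of the ray lies in $N_\rho(\Omega)$. If $h(\xi)=0$, the ray has free points arbitrarily far out.

\begin{lemma}\label{two}
If $R-\rho$ exceeds an absolute constant, then no arc $A$ contains three distinct points at which $h\ge10^{-6}|A|$.
\end{lemma}

\begin{proof}
Let $\xi_1,\xi_2,\xi_3$ be such points. Every point of the ideal triangle they span is within distance $1$ of a side. By (H2) and (H1), it is within an absolute distance $C$ of a point $[\xi_i,t]$ with $t<10^{-6}|A|\le h(\xi_i)$. So the triangle lies in $N_{\rho+C}(\Omega)$.
\end{proof}

The open arc with center $\xi$ and radius $h(\xi)/100$ is called the \emph{zone} $Z(\xi)$. It is empty if $h(\xi)=0$.

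\begin{lemma}\label{cover}
If an open arc $A$ with $|A|\le\pi$ is covered by a family of zones, then some zone $Z(\xi)$ of the family meets $A$ and has $h(\xi)>|A|$.
\end{lemma}

\begin{proof}
Suppose not, and put $A_0=A$. We construct closed arcs $A_{j+1}\subset A_j$ such that $|A_j|=10^{-j}|A|$ and $A_j$ meets no zone of the family with $h>|A_j|$.

Given $A_j$, consider the zones which meet it and have $|A_j|/10<h\le|A_j|$. Their centers lie in an arc of length $1.02|A_j|$, so there are at most two of them by Lemma \ref{two}. Their total length is at most $|A_j|/25$. The rest of $A_j$ consists of at most three arcs, one of which is longer than $0.3|A_j|$. Choose $A_{j+1}$ inside it.

The common point of all $A_j$ lies in $A$ and in no zone of the family, a contradiction.
\end{proof}

\subsection{Subdivision of arcs}

\begin{definition}
Let $I$ be a closed arc with $0<|I|<\pi$. A point $\xi\in I$ is large for $I$ if $h(\xi)\ge|I|/1000$. The arc $I$ is admissible if $h=0$ at its endpoints, at most one $\xi\in I$ has a zone containing an endpoint of $I$, and this $\xi$, if it exists, is large for $I$.

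An arc $J$ is good if there is a free point $[\xi,t]$ with
$$
10^{-3}|J|\le t\le10^3|J|,\qquad \dist(\xi,J)\le10^3|J|.
$$
A cut is a division of an arc into two arcs $J,J'$ such that $J$ is good and $|J'|\ge10^{-6}|J|$.
\end{definition}

\begin{lemma}\label{subdivide}
Every admissible arc $I$ can be divided, by finitely many successive cuts, into admissible arcs of length at most $(1-10^{-6})|I|$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the set of large points of $I$. It has at most two elements by Lemma \ref{two}. Put
$$
G=I\setminus\bigcup_{\xi\in I\setminus\Lambda}Z(\xi).
$$
This set is closed and contains the endpoints of $I$, and $h=0$ on $G\setminus\Lambda$. A subarc of $I$ is admissible if its endpoints lie in $G\setminus\Lambda$ and it contains at most one point of $\Lambda$.

Each component $A$ of $I\setminus G$ is an open arc and a union of zones. By Lemma \ref{cover}, there is $\zeta\in A\setminus\Lambda$ with
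\begin{equation}\label{gap}
|A|<h(\zeta)\le50|A|,\qquad h(\zeta)<|I|/1000 .
\end{equation}
The bound by $50|A|$ holds because $Z(\zeta)\subset A$.

\medskip
{\bf Case I}\quad $\Lambda=\{\xi,\eta\}$ with $\xi\ne\eta$.

By admissibility we may assume that $Z(\xi)\subset I$. Thus
$$
|I|/1000\le h(\xi)\le50|I|,\qquad \dist(\xi,\partial I)\ge h(\xi)/100 .
$$
Let $B$ be the open arc which starts at $\xi$, runs toward $\eta$, and has length $\min\{|\xi-\eta|,h(\xi)/200\}$. We claim that $B$ meets $G$. Otherwise $B$ lies in a component $A$ of $I\setminus G$; take $\zeta$ as in \eqref{gap}. If $|B|=|\xi-\eta|$, then $\xi,\eta,\zeta\in\overline A$ all have $h>|A|$. If $|B|=h(\xi)/200$, then $\xi,\eta,\zeta\in I$ all have $h\ge5\cdot10^{-6}|I|$. Both contradict Lemma \ref{two}.

Divide $I$ at a point of $B\cap G$. This point separates $\xi$ from $\eta$, and its distance from $\partial I$ is at least $h(\xi)/200\ge5\cdot10^{-6}|I|$. So both parts are admissible and short enough. The longer part is good, because $[\xi,h(\xi)]$ is free. Hence the division is a cut.

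\medskip
{\bf Case II}\quad $\Lambda$ has at most one element.

Identify $I$ with $[0,|I|]$ in such a way that $\Lambda\cap[0,|I|/2)=\emptyset$. Call $m\in G$ reachable if $m=0$, or if $[0,m]$ is a finite union of consecutive good arcs with endpoints in $G$ and lengths at most $|I|/100$. We claim that some reachable point exceeds $|I|/4$.

Otherwise the supremum $m_*$ of the reachable points lies in $G\setminus\Lambda$, so $h(m_*)=0$. Choose $t<|I|/1000$ with $[m_*,t]$ free, and a reachable $m\in(m_*-t,m_*]$. Let $m'$ be the first point of $G$ with $m'\ge m_*+t$.

If $m'\le m_*+2t$, then $t\le m'-m\le3t$, and the arc from $m$ to $m'$ is good. If $m'>m_*+2t$, then $m'$ is the right endpoint of a component $A\subset(m_*,m')$ of $I\setminus G$ which contains $m_*+t$. Then $|A|>t$ and $|A|\le m'-m\le3|A|$, and the arc from $m$ to $m'$ is good by \eqref{gap}. In both situations $m'-m<|I|/100$. So $m'>m_*$ is reachable, which proves the claim.

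It follows that there is a reachable point in $(|I|/4,|I|/3)$. Remove the corresponding good arcs from $I$ one after another. Each removal is a cut, since the remaining arc is longer than $|I|/2$. All the resulting arcs are admissible and have length at most $3|I|/4$.
\end{proof}

\subsection{Existence of the triangulation}

\begin{proposition}\label{tiling}
If $R$ is a sufficiently large absolute constant, there is a locally finite, edge-to-edge tiling of $\HH$ by ideal triangles such that

{\rm(i)} the center of each triangle is at distance at least $10$ from $\Omega$;

{\rm(ii)} each edge contains, arbitrarily far out in both directions, points at distance at least $10$ from $\Omega$.
\end{proposition}

\begin{proof}
Since $h\le1$, Lemma \ref{cover} shows that each open arc of length $1$ contains a point lying in no zone. Choose three such points within $1/2$ of three equally spaced directions. They divide the circle into three admissible arcs with lengths in $(1,\pi)$. They span the first triangle, whose center is within an absolute distance of $o$ by (H2) and (H3).

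Apply Lemma \ref{subdivide} to these arcs, then to all the resulting arcs, and so on. For each cut, add the ideal triangle spanned by the three endpoints of $J$ and $J'$. After $n$ rounds, finitely many triangles tile an ideal polygon whose sides subtend arcs of length at most $(1-10^{-6})^n\pi$. These polygons exhaust $\HH$, so we obtain a locally finite tiling.

Consider a cut, and let $\xi$ be an endpoint of $J$. The three vertices of its triangle have mutual distances at least $10^{-6}|J|$. By (H1) and (H2), the point $[\xi,|J|]$ is within an absolute distance of all three sides. As $J$ is good, it is also within an absolute distance of a free point. By (H3), every center is therefore within a distance $C_1$ of a free point, where $C_1$ does not depend on $\rho$ or $R$.

Take $\rho=C_1+11$, and then $R$ as in Lemma \ref{two}. This gives (i). Every vertex $\xi$ has $h(\xi)=0$, and an edge ending at $\xi$ is asymptotic to the ray from $o$ to $\xi$. This gives (ii).
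\end{proof}

\section{Global smooth nets}

\subsection{Transition between two pseudospherical nets}

In the following lemma it is essential that the ratio $\varepsilon_+/\varepsilon_-$ is unrestricted, and that the two given nets are matched exactly.

\begin{lemma}\label{transition}
Let $\gamma:\RR\to\HH$ be a unit speed geodesic bounding the open half-planes $H_\pm$. Let $K_\pm$ be nonzero parabolic Killing fields, each fixing an endpoint of $\gamma$, and let $L,\delta_0>0$. Then there are $\delta,\varepsilon_0>0$ and an embedding $\Phi:[-3\delta,3\delta]\times[-L,L]\to\HH$ with the following properties.

{\rm(i)} $\dist(\Phi(s,y),\gamma(y))<\delta_0$, and $\Phi(s,y)\in H_\pm$ for $\pm s\ge\delta$.

{\rm(ii)} For all $\varepsilon_+,\varepsilon_-\in(0,\varepsilon_0]$, the interior $W$ of the image of $\Phi$ carries a smooth net which coincides with ${\mathscr N}(\varepsilon_\pm K_\pm)$ where $\pm s>2\delta$.
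\end{lemma}

\begin{proof}
{\bf Step I}\quad The initial curve.

Fix $k_0>1$ with $k_0\tanh(L+1)<1$. The orbits of $K_\pm$ through $\gamma(0)$ are horocycles orthogonal to $\gamma$. Their halves in $H_\pm$ form a $C^{1,1}$ curve whose geodesic curvature has absolute value $1$. Mollify it near $\gamma(0)$. For any $\delta>0$ this gives a smooth unit speed curve $c:\RR\to\HH$ which runs along these half-orbits for $\pm s\ge\delta$, and whose curvature satisfies $|k|\le k_0$.

Let $\nu$ be the unit normal of $c$ with $\nu(0)$ close to $\gamma'(0)$, and fix the sign of $k$ by $\nabla_s\nu=kc'$. Put
$$
\Phi(s,y)=\exp_{c(s)}(y\nu(s)),\qquad J(s,y)=\cosh y+k(s)\sinh y .
$$
For $|y|\le L+1$, the function $J=|\Phi_s|$ lies between two positive constants independent of $\delta$. Let $P=[-4\delta,4\delta]\times[-L-1,L+1]$. In Fermi coordinates about $\gamma$, the Jacobian matrix of $\Phi$ on $P$ is $\operatorname{diag}(J,1)+O(\delta)$. For small $\delta$ its symmetric part is positive definite, so $\Phi$ embeds the convex set $P$. For $\pm s\ge\delta$, the normal geodesic through $c(s)$ shares an endpoint with $\gamma$, and hence stays in $H_\pm$. Thus (i) holds for small $\delta$. From now on $\delta$ and $c$ are fixed.

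\medskip
{\bf Step II}\quad The Cauchy problem.

Let $\varepsilon=\max\{\varepsilon_+,\varepsilon_-\}$ be small. The constants below do not depend on $\varepsilon_\pm$. For $\pm s\ge\delta$, let $\theta_0(s)$ be the constant $\arcsin|\varepsilon_\pm K_\pm(c(s))|$. In between, interpolate by a convex combination with a fixed smooth cut-off function. Then
$$
0<\theta_0\le C\varepsilon,\qquad|\theta_0'|\le C\varepsilon .
$$
Introduce $x\in\RR$ by $dx=ds/\sin\theta_0(s)$, and solve \eqref{sg} with
\begin{equation}\label{data}
\theta(x,0)=\theta_0(s),\qquad\theta_y(x,0)=k(s)\sin\theta_0(s).
\end{equation}
The nonlinearity is smooth and globally Lipschitz, so there is a unique smooth solution on $\RR^2$.

Fix $s_0$, and put $x_0=x(s_0)$ and $m=\theta_0(s_0)$. Note that
$$
\Big|\frac{ds}{dx}\Big|\le C\varepsilon,\qquad
\Big|\frac{d\log\theta_0}{dx}\Big|=|\theta_0'|\,\frac{\sin\theta_0}{\theta_0}\le C\varepsilon .
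$$
Hence, for $y=0$ and $|x-x_0|\le L+1$, the function $\phi=\theta/m$ satisfies
$$
\phi=1+O(\varepsilon),\qquad\phi_x=O(\varepsilon),\qquad\phi_y=k(s_0)+O(\varepsilon).
$$
It solves $\phi_{yy}-\phi_{xx}=\sin(2m\phi)/(2m)$, and the right side is at most $|\phi|$ in absolute value. By d'Alembert's formula and Gronwall's inequality, $\phi$ is uniformly bounded on $|x-x_0|+|y|\le L+1$. There $w=\phi-J(s_0,y)$ satisfies $w_{yy}-w_{xx}=w+O(\varepsilon^2)$, and $w,w_x,w_y$ are $O(\varepsilon)$ at $y=0$. The same argument gives $|w|+|\nabla w|=O(\varepsilon)$. Since $s_0$ is arbitrary,
\begin{equation}\label{estimate}
\theta(x(s),y)=\theta_0(s)\big(J(s,y)+O(\varepsilon)\big),\qquad
\theta_x=O(\varepsilon^2),\qquad|y|\le L+1 .
\end{equation}
In particular, $0<\theta<\pi/2$ in this strip for small $\varepsilon$.

\medskip
{\bf Step III}\quad Return to the hyperbolic plane.

The metric \eqref{metric} on the strip has curvature $-1$, so it has a locally isometric developing map $X$ into $\HH$. By \eqref{data}, the line $y=0$ has arclength $s$ and geodesic curvature $\theta_y/\sin\theta=k$. Using $(s,y)$ as variables, we can normalize $X$ so that $X(s,0)=c(s)$ and $X_y(s,0)=\nu\cos\theta_0$.

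By \eqref{estimate}, the $y$-lines have speed $\cos\theta=1+O(\varepsilon^2)$ and geodesic curvature of size $|\theta_x|/\cos\theta=O(\varepsilon^2)$. The vector $X_s$ is orthogonal to $X_y$ and has length $\sin\theta/\sin\theta_0=J+O(\varepsilon)$. Therefore
$$
\|X-\Phi\|_{C^1(P)}=O(\varepsilon).
$$
For small $\varepsilon$, the map $X$ embeds $P$, and its image contains $\overline W$. It carries the net $\partial_y\pm\partial_x$ to a smooth net on $W$.

Let $\pm s\ge3\delta/2$ and $|y|\le L+1$. Since $ds/dx=O(\varepsilon)$, the interval of dependence of this point lies in $\pm s\ge\delta$. There \eqref{data} are the Cauchy data of ${\mathscr N}(\varepsilon_\pm K_\pm)$ on the horocycle $c$. By uniqueness, $\theta$ is the function belonging to that net. The map $X$ is its parametrization, since the two local isometries agree to first order along $y=0$. This proves (ii).
\end{proof}

\subsection{Global existence}

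\begin{proposition}\label{existence}
With $R$ as in Proposition \ref{tiling}, the domain $\Omega$ carries a smooth net.
\end{proposition}

\begin{proof}
In each triangle of the tiling, take the three mutually tangent horocycles centered at the vertices. They cut the triangle into three cusps and a central part. The central part lies within distance $1$ of the center. Each cusp is isometric to $\{0\le z_1\le1,\ z_2\ge1\}$, and its horocyclic cross sections have length at most $1$.

By Proposition \ref{tiling}, there are $1=t_0<t_1<\cdots\to\infty$, depending on the cusp, such that the cross sections $z_2=t_n$ are at distance at least $9$ from $\Omega$. They cut the cusp into compact \emph{blocks}. The blocks form a locally finite family covering $\overline\Omega$. To each block $B$ assign a nonzero parabolic Killing field $K_B$ fixing the vertex of its cusp.

The corners of the blocks on both sides of an edge divide it into compact segments. Those which meet $\overline\Omega$ are called \emph{seams}. A seam $\sigma$ lies on exactly one block $B_\pm$ on each side, and its endpoints are at distance at least $9$ from $\Omega$. Write $\sigma=\gamma([-L-2,L+2])$, and apply Lemma \ref{transition} with $K_\pm=K_{B_\pm}$. We obtain an open set $W_\sigma$ and a threshold $\varepsilon_\sigma$.

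The segments $\gamma([-L,L])$ form a locally finite family of disjoint compact sets. So the numbers $\delta_0<1/2$ can be chosen such that the sets $\overline W_\sigma$ are disjoint, and each lies in the interior of the corresponding $B_-\cup B_+$. The two ends $y=\pm L$ of $W_\sigma$ miss $\overline\Omega$. By Lemma \ref{transition} (i), the geodesic $\gamma$ meets $W_\sigma$ near $\gamma(0)$ and can leave it only through these ends. Hence $\sigma\cap\overline\Omega\subset W_\sigma$.

A block $B$ is compact and has finitely many seams. Choose $\varepsilon_B>0$ below the thresholds of all these seams, and such that $|\varepsilon_BK_B|<1$ on $B$. On $\Omega\cap W_\sigma$, use the net of Lemma \ref{transition} with $\varepsilon_\pm=\varepsilon_{B_\pm}$. Every other point of $\Omega$ is interior to a block $B$, and there we use ${\mathscr N}(\varepsilon_BK_B)$. A point of $\Omega\cap\partial W_\sigma$ has $s=\pm3\delta$, so the two definitions agree near it. The net is therefore smooth on $\Omega$.
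\end{proof}

\section{Necessary condition for a global immersion}

In this section we assume that $N_R(\Delta)$ has a $C^2$ isometric immersion, where $\Delta$ is an ideal triangle, and derive a contradiction for large $R$. The symbol $o(1)$ denotes a quantity bounded by a function of $R$ alone which tends to $0$ as $R\to\infty$.

Let $d_1,d_2,d_3$ be the signed distances to the sides of $\Delta$, negative inside $\Delta$, and let $d=\max_i d_i$. Outside $\Delta$, exactly one $d_i$ is positive, and $d=\dist(\cdot,\Delta)$.

\subsection{Area of coordinate rectangles}

The domain $\{d<R\}$ is simply connected. By Lemma \ref{hw}, it has a $C^1$ local diffeomorphism $(u,v)$ to $\RR^2$ whose coordinate fields $U,V$ have unit length, each being parallel along the integral curves of the other. Orient $\HH$ so that the angle $\omega$ from $U$ to $V$ lies in $(0,\pi)$.

A \emph{rectangle} is a continuous lift under $(u,v)$ of a product of two intervals, which may be degenerate. Lifted paths have length at most $\int(|du|+|dv|)$. So a rectangle in $\{d\le r\}$ can be enlarged by a margin $L$ on all four sides if $r+2L<R$. We write $p+(s,t)$ for the point of a rectangle through $p$ whose coordinates exceed those of $p$ by $(s,t)$.

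Equating holonomy with area gives the formula of Hazzidakis:
\begin{equation}\label{hazz}
\int_{u_0}^{u_1}\!\!\int_{v_0}^{v_1}\sin\omega\,dv\,du
=\omega(u_1,v_1)-\omega(u_0,v_1)-\omega(u_1,v_0)+\omega(u_0,v_0)<2\pi .
\end{equation}

\begin{lemma}\label{area}
Every rectangle in $\{d<30\}$ has area $o(1)$, whatever the lengths of its sides.
\end{lemma}

\begin{proof}
We may assume the rectangle compact. Enlarge it by the margin $R/4$. By \eqref{hazz}, each of the four margins contains a full coordinate segment on which the integral of $\sin\omega$ is at most $\eta=8\pi/R$. These segments bound a rectangle $Q=[u_0,u_1]\times[v_0,v_1]$ containing the given one. Put
$$
g_1(u)=\omega(u,v_1)-\omega(u,v_0),\qquad g_2(v)=\omega(u_1,v)-\omega(u_0,v).
$$
By \eqref{hazz}, each $g_j$ is increasing and carries the area measure of $Q$ to Lebesgue measure on an interval of length less than $2\pi$. So the part of $Q$ where $|\sin g_j|\le\eta^{1/2}$ has area at most $2\pi\eta^{1/2}$.

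On the other hand, $\int|\sin g_j|\le2\eta$, so the set where $|\sin g_j|>\eta^{1/2}$ has length at most $2\eta^{1/2}$. Since $\sin\omega\le1$, the area of $Q$ is at most $4\pi\eta^{1/2}+4\eta$.
\end{proof}

\subsection{Collapse of the two families of characteristics}

Let $G^\ell$ be the geodesic flow on the unit tangent bundle. A \emph{path} will mean a locally finite concatenation of coordinate segments, parametrized by arclength.

\begin{lemma}\label{field}
There is a continuous unit vector field $e$ on $\{d<25\}$ with the following properties.

{\rm(i)} Along a coordinate segment of any length in $\{d<25\}$, the field $e$ is parallel up to $o(1)$. In particular, $\langle U,e\rangle$ changes by $o(1)$ along $v$-segments, and $\langle V,e\rangle$ changes by $o(1)$ along $u$-segments.

{\rm(ii)} On $\{d<20\}$, the continuous functions
$$
a(p)=\frac12\int_{-1}^1\langle U,e\rangle(p+(s,0))\,ds,\qquad
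b(p)=\frac12\int_{-1}^1\langle V,e\rangle(p+(0,t))\,dt
$$
satisfy $\max\{|a|,|b|\}=1-o(1)$.

{\rm(iii)} If $c$ is a path of length $1$ from $p$ to $q$ in $\{d<20\}$, then $e(q)$ is $o(1)$-close to $G^\ell e(p)$, where $\ell=\int\langle c',e\rangle$.
\end{lemma}

\begin{proof}
Center the coordinates at $p$, and regard $T_p\HH$ as a complex line. For $|s|,|t|\le1$, transport $U(s,0)$ and $V(0,t)$ to $p$ along the axes. The results are
\begin{equation}\label{transport}
U_p(s)=\exp\big(i(\omega(0,0)-\omega(s,0))\big)U(p),\qquad
V_p(t)=\exp\big(i(\omega(0,t)-\omega(0,0))\big)V(p).
\end{equation}
By \eqref{hazz} and Lemma \ref{area}, the angle from $U_p(s)$ to $V_p(t)$ is
$$
\vartheta(s,t)=\omega(s,0)+\omega(0,t)-\omega(0,0)=\omega(s,t)+o(1).
$$
Hence
$$
\iint|U_p(s)^2-V_p(t)^2|\,ds\,dt=2\iint|\sin\vartheta|\,ds\,dt=o(1),
$$
where the squares lie in the tensor square of $T_p\HH$. Put $z(p)=\frac12\int_{-1}^1U_p(s)^2ds$. Then $U_p^2$ and $V_p^2$ are $o(1)$-close to $z(p)$ in $L^1$, and $|z|=1-o(1)$. As $\{d<25\}$ is simply connected, there is a continuous $e$ with $e^2=z/|z|$. The components of $U_p$ and $V_p$ orthogonal to $e(p)$ are $o(1)$ in $L^1$.

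Let $p,q$ lie on a $v$-segment in $\{d<25\}$. Transport along it takes $U(p)$ to $U(q)$. By \eqref{transport}, \eqref{hazz} and Lemma \ref{area}, it takes $U_p(s)$ to $U_q(s)+o(1)$. So it takes $z(p)$ to $z(q)+o(1)$, and $e(p)$ to $\pm e(q)+o(1)$. The sign is $+$ by continuity along the segment. For a $u$-segment use $z(p)=\frac12\int V_p^2+o(1)$. This proves (i).

Suppose that $|a(p)|,|b(p)|\le1-\delta$ for a fixed $\delta>0$. For large $R$ there are then $s_\pm,t_\pm$ such that $U_p(s_\pm)$ and $V_p(t_\pm)$ make angles less than $1/10$ with $\pm e(p)$. Since $-o(1)<\vartheta<\pi+o(1)$, the values $\vartheta(s_+,t_+)$ and $\vartheta(s_-,t_-)$ are near $0$, while $\vartheta(s_+,t_-)$ and $\vartheta(s_-,t_+)$ are near $\pi$. But the two pairs have the same sum. This proves (ii).

Consider a coordinate segment of length at most $1$ starting at $p$. The velocity of its development in $T_p\HH$ is $o(1)$-close in $L^1$ to a velocity parallel to $e(p)$. Continuous dependence for the equations of development, together with (i), gives the assertion of (iii) for such a segment. It then holds for a $u$-segment followed by a $v$-segment. Any path of length $1$ has the same endpoints as such a pair of segments, and by (i) the integrals of $\langle U,e\rangle du+\langle V,e\rangle dv$ over the two differ by $o(1)$. This proves (iii).
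\end{proof}

A path $c$ is called \emph{$\delta$-straight} if $\int(1-\langle c',e\rangle)\le\delta$ over every subinterval of length at most $1$. Such paths obey a maximum principle.

\begin{lemma}\label{maximum}
Let $c$ be a $\frac12$-straight path in $\{d<20\}$, defined on a closed interval, a closed half-line or $\RR$. Let $m_i$ be the maximum of $0$ and the values of $d_i$ at the endpoints of $c$, if any. Then $d_i\le m_i+1$ along $c$. If $c$ is defined on $[0,\infty)$, then $d(c(\tau))<2$ for large $\tau$.
\end{lemma}

\begin{proof}
The function $f=\sinh d_i$ satisfies $f''=f$ along unit speed geodesics, and $|\nabla f|\le1+|f|$. Write $f$ and $f'=df(e)$ for the values at $c(\tau)$. If $c$ is defined on $[\tau-1,\tau+1]$, Lemma \ref{field} (iii) gives
$$
f(c(\tau\pm1))=f\cosh\ell_\pm\pm f'\sinh\ell_\pm+o(1)(1+|f|),\qquad\tfrac12\le\ell_\pm\le1 .
$$
Since $\cosh\frac12>1.12$, it follows that
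\begin{equation}\label{growth}
\max_\pm f(c(\tau\pm1))\ge1.1f(c(\tau))\qquad\mbox{if }f(c(\tau))\ge1 .
\end{equation}
A point with $d_i>m_i+1$ is at parameter distance more than $1$ from the endpoints, and has $f>1$. If such points exist, \eqref{growth} fails at one where the finite supremum of $f$ is nearly attained. In the same way, \eqref{growth} yields $\limsup_{\tau\to\infty}f(c(\tau))\le1$.
\end{proof}

\subsection{Orbits and straight characteristics}

Fix an odd, continuous, nondecreasing function $\chi$ which vanishes on $[-0.99,0.99]$ and equals $1$ on $[0.995,\infty)$. On $\{d<20\}$ define the continuous map
$$
F(p)=p+\big(\chi(a(p)),\chi(b(p))\big).
$$
Join $p$ to $F(p)$ by a $u$-segment followed by a $v$-segment. By Lemma \ref{field}, this step has length between $1$ and $2$, and both segments are $0.03$-straight. Hence the path traced by an orbit of $F$ is $0.12$-straight.

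A \emph{forward ray} is a $0.03$-straight coordinate half-line in $\{d\le11\}$. A \emph{backward ray} is a forward ray for the field $-e$. Everything in this subsection applies equally to $-e$.

\begin{lemma}\label{rectangle}
{\rm(i)} If the whole orbit of $p$ lies in $\{d\le10\}$, then a forward ray starts at $p$.

{\rm(ii)} If arbitrarily long finite orbits in $\{d\le10\}$ end in a fixed compact set, then there is a backward ray.
\end{lemma}

\begin{proof}
Let $p_0,\dots,p_n$ be an orbit in $\{d\le10\}$, with coordinates $(u_k,v_k)$. We prove three assertions by induction on $n$. The sequences $u_k$ and $v_k$ are monotone. The orbit lies in a rectangle $Q_n\subset\{d\le11\}$ with opposite corners $p_0,p_n$. Every coordinate segment of $Q_n$, directed in the sense in which its coordinate changes along the orbit, is $0.03$-straight.

These are trivial for $n=0$. Assume them for $n$, and enlarge $Q_n$ by the margin $1$. The enlarged rectangle lies in $\{d\le13\}$ and contains $p_{n+1}$. On it, $\langle U,e\rangle$ is a function of $u$ up to $o(1)$. If $k\le n$ and $\pm(u_{k+1}-u_k)>0$, the definition of $F$ therefore gives, at every level $v$,
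\begin{equation}\label{window}
\int_{u_k-1}^{u_k+1}(1\mp\langle U,e\rangle)\,du\le0.02+o(1)\le0.03 .
\end{equation}
For two successive nonzero increments of $u$, these intervals overlap in length at least $1$. So the signs are the same, and $u_k$ is monotone. Every interval of length at most $1$ between $u_0$ and $u_{n+1}$ lies in one of the intervals in \eqref{window}. The same holds for $v$. Thus the directed segments of $Q_{n+1}$ are $0.03$-straight.

Each point of $Q_{n+1}$ lies on a path from $p_0$ to $p_{n+1}$ made of at most three such segments. Lemma \ref{maximum} gives $d\le11$ on $Q_{n+1}$, and the induction is complete.

One pair of sides of $Q_n$ has length at least $n/2$. One of these sides starts at $p_0$ and the other ends at $p_n$. Letting $n\to\infty$ along a subsequence proves (i) and (ii).
\end{proof}

Let $D=\{d<2\}$, and let ${\mathscr E}$ be the set of $p\in D$ whose whole orbit lies in $\{d\le10\}$.

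\begin{lemma}\label{open}
If a forward ray starts at $p\in D$, then $p$ is an interior point of ${\mathscr E}$.
\end{lemma}

\begin{proof}
Center the coordinates at $p$. By symmetry, let the ray be $\{(0,t):t\ge0\}$. Take $q_0=(u_0,v_0)\in D$ with $|u_0|,|v_0|\le10^{-3}$. The half-line $\{(0,t):t\ge v_0\}$ is $0.032$-straight. Write $q_k=F^k(q_0)=(u_k,v_k)$, and let $I_k$ be the smallest interval containing $0,u_0,\dots,u_k$.

We show by induction that $v_k$ is nondecreasing, that $I_k\times[v_k,\infty)$ lifts to a rectangle containing $q_k$ and a tail of the ray, and that $\Gamma_k=\{u_k\}\times[v_k,\infty)$ is $0.04$-straight and lies in $\{d\le3\}$. For $k=0$ this follows from Lemma \ref{field} (i) and Lemma \ref{maximum}.

Assume it up to $k$. Since $\Gamma_k$ is $0.04$-straight, $b(q_k)\ge-0.02$, and so $v_{k+1}\ge v_k$. Enlarging by the margin $1$ and then restricting, we obtain the rectangle $I_{k+1}\times[v_{k+1},\infty)$. Each of its points is within distance $1$ of one of $\Gamma_0,\dots,\Gamma_k$, so it lies in $\{d\le4\}$. Lemma \ref{field} (i) now compares $\Gamma_{k+1}$ directly with the line $u=0$, with an error independent of $k$. It shows that $\Gamma_{k+1}$ is $0.04$-straight.

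The orbit from $q_0$ to $q_{k+1}$, followed by $\Gamma_{k+1}$, is a $\frac12$-straight path in $\{d<20\}$ whose only endpoint is $q_0\in D$. By Lemma \ref{maximum} it lies in $\{d\le3\}$. This completes the induction, and $q_0\in{\mathscr E}$.
\end{proof}

\subsection{Nonexistence near an ideal triangle}

\begin{proposition}\label{nonexistence}
If $R$ is a sufficiently large absolute constant, then $N_R(\Delta)$ has no $C^2$ isometric immersion into $\RR^3$.
\end{proposition}

\begin{proof}
{\bf Step I}\quad If there is a forward ray, then ${\mathscr E}=D$.

Let $O_i$ be the set of $p\in D\setminus{\mathscr E}$ whose first orbit point with $d>10$ has $d_i>10$. Up to that point, Lemma \ref{maximum} gives $d_j\le3$ for $j\ne i$. So $O_i$ is open by the continuity of $F$. The set ${\mathscr E}$ is open by Lemmas \ref{rectangle} (i) and \ref{open}. Since $D$ is connected, it equals one of the four disjoint sets $O_1,O_2,O_3,{\mathscr E}$. A forward ray has a tail in $D$ by Lemma \ref{maximum}, so its existence implies ${\mathscr E}\ne\emptyset$ by Lemma \ref{open}.

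\medskip
{\bf Step II}\quad There is a backward ray.

Choose a closed ball $B$ about the center of $\Delta$ so large that $\{d\le10\}\setminus B$ splits into three sets $L_1,L_2,L_3$ at mutual distances greater than $2$, with $d_i<-2$ on $L_i$. Thus $L_i$ leads to the vertex opposite the $i$-th side. Suppose that there is no backward ray. By Lemma \ref{rectangle} (ii), there is $n_0$ such that no orbit of $n_0$ or more steps in $\{d\le10\}$ ends in $B$.

Take $p^i\in D\cap L_i$ at distance more than $2n_0$ from $B$. As long as its orbit stays in $\{d\le10\}$, it avoids $B$, and hence stays in $L_i$. So $p^i\notin O_i$. None of the $O_i$ is then equal to $D$, and therefore ${\mathscr E}=D$. Now $F^{n_0}$ maps the connected set $D$ continuously into $L_1\cup L_2\cup L_3$, and $F^{n_0}(p^i)\in L_i$ for each $i$. This is impossible.

\medskip
{\bf Step III}\quad Conclusion.

Apply Steps I and II to both $e$ and $-e$. For either field, every orbit starting in $D$ stays in $\{d\le10\}$. Choose $p$ with $1<d(p)<2$. Its two orbits, one of them reversed, form a $\frac12$-straight path in $\{d<20\}$ defined on $\RR$. Lemma \ref{maximum} gives $d(p)\le1$, a contradiction.
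\end{proof}

\section{Global smooth isometric immersions}

\subsection{The criterion}

\begin{proof}[Proof of Theorem \ref{main}]
Let $R$ be large enough for Propositions \ref{existence} and \ref{nonexistence}. Part (i) follows from Proposition \ref{existence} and Lemma \ref{bonnet}. The set $N_R(\Delta)$ is convex, so it lifts to the universal cover of any domain containing it. Part (ii) thus follows from Proposition \ref{nonexistence}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iff}]
Clearly (i) implies (ii). If $\Delta\subset N_r(E)$, then $N_R(\Delta)\subset N_{r+R}(E)$, so (ii) implies (iii) by Theorem \ref{main} (ii). Since $N_R(N_r(E))\subset N_{r+R}(E)$, (iii) implies (i) by Theorem \ref{main} (i).
\end{proof}

\begin{remark}
The net of Proposition \ref{existence}, with the second fundamental form $2\sqrt{1+\kappa}\,\sin\omega\,du\,dv$, also gives a smooth isometric immersion of the universal cover of $\Omega$ into the three-dimensional space form of any curvature $\kappa>-1$.
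\end{remark}

\subsection{Large domains which can be immersed}

\begin{proof}[Proof of Theorem \ref{examples}]
(i) Let $(r,\varphi)$ be geodesic polar coordinates, and put $\psi=\varphi-r/(2R+2)$ modulo $2\pi$. For $j=0,1$ set
$$
A_j=\{r\ge1,\ |\psi-j\pi|\le\pi/4\},\qquad\Omega_j=\HH\setminus A_j .
$$
The sets $A_j$ are disjoint, so $\Omega_0\cup\Omega_1=\HH$. Each $\Omega_j$ is star-shaped in the coordinates $(r,\psi)$, and hence simply connected.

Every radial ray contains points with $\psi=j\pi$ and $r$ arbitrarily large. On the ball of radius $R+1$ about such a point, $r$ differs from its central value by at most $R+1$, and the variation of $\varphi$ tends to $0$ as $r\to\infty$. So this ball lies in $A_j$ for large $r$. Every geodesic ray is asymptotic to a radial one, and therefore leaves $N_R(\Omega_j)$. Theorem \ref{main} (i) applies.

(ii) Work in the upper half-plane, and let $M$ be large. Let $E$ be the union of the horodisk $\{z_2\ge M\}$, the closed horodisks of Euclidean diameter $1$ tangent to the axis at $4nM$, $n\in\mathbb Z$, and the Euclidean broken lines with vertices
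$$
(4nM,1),\qquad(4nM+M,1),\qquad(4nM+M,M).
$$
The horodisks are joined in the pattern of a tree, so $E$ has a simply connected open neighborhood $\Omega\subset N_1(E)$.

The points at infinity of $N_R(\Omega)$ are $\infty$ and the numbers $4nM$. A geodesic from $4nM$ to another of these points passes within distance $1$ of $(4nM,\sqrt M)$, whose distance from $E$ is at least $\frac12\log M$. For large $M$, the set $N_R(\Omega)$ thus contains no complete geodesic, and Theorem \ref{main} (i) applies.
\end{proof}

\end{document}
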